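\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\rt}{\mathbf{RT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KK}{\mathcal{K}}

\begin{document}

\title{On the Ramsey-Tur\'an threshold of the octahedron}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\rt(n,H,f(n))$ be the largest number of edges in an $H$-free graph with $n$ vertices and independence number at most $f(n)$. We locate the point at which this function stops being quadratic when $H$ is the octahedron $K_{2,2,2}$, a graph singled out by Erd\H{o}s, Hajnal, S\'os, and Szemer\'edi. It is $\Omega(n^2)$ for $f(n)=n\exp(-c(\log n/\log\log n)^{1/3})$, and it is $o(n^2)$ for $f(n)=n\exp(-\omega(\log n)^{1/3})$ whenever $\omega\to\infty$. For $K_4$ the corresponding exponent is $1/2$. We also determine the rate of decay past the threshold; in particular $\rt(n,K_{2,2,2},n^{1-\delta})=n^{2-\delta^{3/2+o(1)}}$ as $\delta\to0$. These results are the first case of an infinite sequence: for copies of $K_r$ in graphs without the $(r+1)$-partite graph $K_{2,\dots,2}$, the threshold is $n\exp(-(\log n)^{1/(r+1)+o(1)})$.
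\end{abstract}

\section{Introduction}

For a graph $H$ and a function $f$, the \textbf{Ramsey-Tur\'an number} $\rt(n,H,f(n))$ is the largest number of edges in an $H$-free graph $G$ with $n$ vertices and $\alpha(G)\le f(n)$. Its study began with Erd\H{o}s and S\'os~\cite{ES}, and the survey~\cite{SS} describes its history. Put
\[
\theta(H)=\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac{\rt(n,H,\epsilon n)}{n^2}.
\]
The first question about $H$ is whether $\theta(H)>0$. If it is, the next is how far $f$ must be lowered before $\rt(n,H,f(n))$ becomes $o(n^2)$. The place where this happens is the \textbf{threshold function} of $H$. Balogh and Lenz~\cite{BL} count finding it among the main problems of the area; see~\cite{BHS} for results on cliques. We say that $H$ has \textbf{threshold exponent} $\gamma\in(0,1)$ if $\rt(n,H,ne^{-(\log n)^a})$ is $\Omega(n^2)$ for $0<a<\gamma$ and is $o(n^2)$ for $\gamma<a<1$.

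The model case is $K_4$. Szemer\'edi~\cite{Sz} and Bollob\'as and Erd\H{o}s~\cite{BE} proved that $\theta(K_4)=1/8$. Sudakov~\cite{Su} proved that
\begin{equation}\label{sudakov}
\rt\bigl(n,H,ne^{-\omega\sqrt{\log n}}\bigr)=o(n^2)\qquad\text{if }\omega\to\infty,
\end{equation}
for $K_4$ and, more generally, for every $H$ whose vertex set is the union of two sets inducing forests. Fox, Loh, and Zhao~\cite{FLZ} then showed that
\begin{equation}\label{flz}
\rt\bigl(n,K_4,ne^{-o(\sqrt{\log n/\log\log n})}\bigr)\ge\left(\tfrac18-o(1)\right)n^2 .
\end{equation}
Hence $K_4$ has threshold exponent $1/2$.

The best known test case beyond cliques is the octahedron $K_{2,2,2}$. Its vertex set splits into two induced paths, so \eqref{sudakov} applies to it. Erd\H{o}s, Hajnal, S\'os, and Szemer\'edi posed the following problem, which is repeated in~\cite{SS,Su,BL,LRSS}.

\begin{problem}\label{pzero}(\cite[p.~72]{EHSS})
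Is $\theta(K_{2,2,2})=0$?
\end{problem}

A positive answer would say that the threshold function of the octahedron is $n$, while \eqref{sudakov} leaves room for it to be as low as that of $K_4$. So Problem~\ref{pzero} is the first step of a finer question.

\begin{problem}\label{pthr}
Find the threshold function of $K_{2,2,2}$.
\end{problem}

We also consider the counting version introduced by Balogh, Liu, and Sharifzadeh~\cite{BLS}. Let $\rt(n,K_r,H,f(n))$ be the largest number of copies of $K_r$ in an $H$-free graph with $n$ vertices and independence number at most $f(n)$. Write $K_{r+1}(2)$ for the complete $(r+1)$-partite graph with classes of size two, so that $K_3(2)$ is the octahedron. Without a condition on the independence number, a $K_{r+1}(2)$-free graph can contain $\Omega(n^r)$ copies of $K_r$, and Problems~\ref{pzero} and~\ref{pthr} make sense for every $r\ge 2$.

\section{Results}

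Our main result is that the octahedron has threshold exponent $1/3$. Its threshold therefore lies strictly between $n$ and the threshold of $K_4$.

\begin{theorem}\label{octa}
\begin{itemize}
\item[(i)] For every $\epsilon>0$ there is a $c>0$ such that for all large $n$,
\[
\rt\bigl(n,K_{2,2,2},ne^{-c(\log n/\log\log n)^{1/3}}\bigr)\ge\left(\tfrac1{16}-\epsilon\right)n^2 .
\]
\item[(ii)] If $\omega=\omega(n)\to\infty$, then $\rt\bigl(n,K_{2,2,2},ne^{-\omega(\log n)^{1/3}}\bigr)=o(n^2)$.
\end{itemize}
\end{theorem}

Part (i) implies that the answer to Problem~\ref{pzero} is negative. The two parts together answer Problem~\ref{pthr} to the precision that \eqref{sudakov} and \eqref{flz} give for $K_4$. As in that case, a power of $\log\log n$ remains between the two exponents.

The next theorem describes the decay beyond the threshold, and it does so for every $r$.

\begin{theorem}\label{general}
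For every $r\ge2$ there are $c,C>0$ such that the following holds for large $n$. Let $1\le L\le c\log n$ and $\Lambda=(L^{r+1}/\log n)^{1/r}$. Then
\[
c\,n^r\exp\Bigl(-C\Lambda\log^{1/r}\bigl(\tfrac{\log n}{L}\bigr)\Bigr)
\le\rt\bigl(n,K_r,K_{r+1}(2),ne^{-L}\bigr)\le C\,n^r\exp(-c\Lambda).
\]
\end{theorem}

Taking $L=(\log n)^a$ shows that the number of copies of $K_r$ can be $\Omega(n^r)$ when $a<1/(r+1)$ and must be $o(n^r)$ when $a>1/(r+1)$. Thus each of $1/3,1/4,1/5,\dots$ is the exponent of a threshold. Taking $r=2$ and $L=\delta\log n$ gives the following.

\begin{corollary}
There are $c,C>0$ such that for every sufficiently small $\delta>0$ and all large $n$,
\[
n^{2-C\delta^{3/2}\sqrt{\log(1/\delta)}}\le\rt(n,K_{2,2,2},n^{1-\delta})\le n^{2-c\delta^{3/2}}.
\]
\end{corollary}

The octahedron also supplies the missing case in a classification of complete multipartite graphs. Only part (ii) below is new.

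\begin{corollary}\label{multi}
Let $H$ be a complete multipartite graph with at least two classes.
\begin{itemize}
\item[(i)] If $H=K_{a,b}$ or $H=K_{1,a,b}$, then $\theta(H)=0$.
\item[(ii)] If $H=K_{2,a,b}$ with $a,b\ge2$, then $H$ has threshold exponent $1/3$.
\item[(iii)] If $H=K_{1,1,a,b}$, then $H$ has threshold exponent $1/2$.
\item[(iv)] Otherwise $\rt(n,H,n^{1-\delta})\ge\lfloor n^2/4\rfloor$ for some $\delta>0$ and all large $n$.
\end{itemize}
\end{corollary}

All of these statements follow from one construction and one embedding theorem.

\begin{theorem}[Construction]\label{constr}
For every $r\ge2$ there are $c_1,C_1>0$ such that the following holds. Let $L\ge1$, let $\sigma$ be an integer with $2\le\sigma\le e^L$, and put $\tau=\sqrt{L/\sigma}$. If $\log n\ge C_1L\sigma^r\log\sigma$, then there is an $n$-vertex graph $G$ with these properties.
\begin{itemize}
\item[(i)] $G$ is $K_{r+1}(2)$-free.
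\item[(ii)] $\alpha(G)\le4e^{-L}n$.
\item[(iii)] $G$ contains at least $(n/r-\sqrt n)^rP^{r(r-1)}$ copies of $K_r$, where
\[
P=\max\bigl\{\tfrac12-\tau-C_1L^{-1/2},\ c_1e^{-C_1\tau^2}\bigr\}.
\]
\end{itemize}
\end{theorem}

Let $T$ be a tree with $h\ge2$ vertices and color classes $T_0,T_1$. Take disjoint copies $T,T'$ of it and add all edges between them except those between $T_0$ and $T_0'$. Then add $r-2$ independent sets of size $h$, each joined to all vertices outside it. Call the resulting graph $H_r(T)$. If $T$ is a star with $b$ leaves and $T_0$ consists of its center, then $H_2(T)=K_{2,b,b}$. For $b=2$ the graph $H_r(T)$ contains $K_{r+1}(2)$.

\begin{theorem}\label{upper}
For every $r\ge2$ and every such tree $T$ there are $c,C>0$ such that for $0<L\le\log n$ and $\Lambda=(L^{r+1}/\log n)^{1/r}$,
\[
\rt\bigl(n,K_r,H_r(T),ne^{-L}\bigr)\le Cn^re^{-c\Lambda}.
\]
\end{theorem}

Consequently every graph $H$ with $K_{2,2,2}\subseteq H\subseteq H_2(T)$ has threshold exponent $1/3$.

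Section~\ref{seccube} collects standard facts about the cube, and Section~\ref{secformer} recalls the constructions from which ours starts. The construction is given in Section~\ref{secconstr}. In Section~\ref{secproofs} we prove Theorem~\ref{constr} and deduce the other results from Theorems~\ref{constr} and~\ref{upper}. Theorem~\ref{upper} is proved in Section~\ref{seclower}, and Section~\ref{secopen} lists open problems. Logarithms are natural.

\section{Properties of the cube}\label{seccube}

For $m\ge2$, divide $[-1,1]^k$ into $m^k$ congruent cubes and let $Q(k,m)$ be the set of their centers. Then $Q(k,m)=-Q(k,m)\subseteq m^{-1}\mathbb Z^k$. We write $|\cdot|$ for the Euclidean norm.

\begin{itemize}
\item[(P1)] If $m\ge\sqrt{k/L}$ and $A\subseteq Q(k,m)$ has density at least $e^{-L}$, then there are $z,z'\in A$, possibly equal, with $|z+z'|\le5\sqrt L$.
\item[(P2)] Let $z$ be uniform in $Q(k,m)$ and let $\xi\in\{\pm1\}^k$. The probability that $\ip z\xi>\tau\sqrt k$ does not depend on $\xi$. For $\tau\ge0$ it is at least $\frac12-\tau-O(k^{-1/2})$. If $k\ge3$ and $\tau^2\le k/100$, it is also at least $ce^{-C\tau^2}$, for absolute constants $c,C>0$.
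\item[(P3)] If $\xi$ is uniform in $\{\pm1\}^k$, $|u|\le R$ and $a>0$, then $\ip u\xi>a$ with probability at most $e^{-a^2/(2R^2)}$.
\item[(P4)] Let $W$ be a finite set, $s$ a positive integer and $k\ge3s\log|W|$. There is a map $\phi:W\to\{\pm1\}^k$ such that whenever $|u|\le R$, fewer than $s$ elements $w\in W$ satisfy $\ip u{\phi(w)}>2R\sqrt{k/s}$.
\end{itemize}

For (P1), recall that sets at distance $a$ in Gaussian space have measures whose product is at most $e^{-a^2/4}$ \cite{Ma}. The same holds for the uniform measure on $[-1,1]^k$, which is the image of the Gaussian measure under a $1$-Lipschitz map. So the union of the small cubes with centers in $A$ is within distance $\sqrt{8L}$ of its negative. Every point of a small cube is within $\sqrt k/m\le\sqrt L$ of its center, and $\sqrt8+2<5$.

In (P2), the inner product is a sum of $k$ independent symmetric variables in $[-1,1]$, each of variance at least $1/4$. The first bound follows from the Berry-Esseen theorem. For the second, split the sum into $q=\lfloor64\tau^2\rfloor+1$ blocks, each with at least $k/(2q)$ terms. By the Paley-Zygmund inequality, each block is at least $\frac14\sqrt{k/(2q)}$ with probability bounded away from zero. If this happens for all blocks, the sum exceeds $\tau\sqrt k$.

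Property (P3) is Hoeffding's inequality. For (P4), choose $\phi$ at random. A sum $Z$ of $s$ independent signs satisfies $\mathbb E e^{Z^2/(4s)}\le\sqrt2$. Hence the sum of $s$ given vectors $\phi(w)$ has norm greater than $2\sqrt{sk}$ with probability at most $(\sqrt2/e)^k<e^{-k/3}\le|W|^{-s}$. So we may assume that no such sum is that long, and then (P4) follows from the Cauchy-Schwarz inequality.

We also need a form of Erd\H{o}s's theorem on graphs of large girth~\cite{Er59}.

\begin{itemize}
\item[(P5)] For all large $M$ there is an $M$-vertex graph with no $C_3$ and no $C_4$ in which any two vertex sets of size at least $M^{0.9}$, disjoint or not, are joined by an edge.
\end{itemize}

Indeed, consider the random graph with edge probability $M^{-0.85}$. With high probability it has at most $M^{0.7}$ cycles of length $3$ or $4$, and by Chernoff's inequality it has $\Omega(M^{0.95})$ edges between any two disjoint sets of size $\lfloor M^{0.9}/2\rfloor$. Delete one edge from each short cycle.

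\section{Former constructions}\label{secformer}

This section is motivation and is not used in the proofs.

\textbf{The Bollob\'as-Erd\H{o}s graph}~\cite{BE}. Both parts consist of points of a high dimensional sphere. Two points in the same part are adjacent if they are nearly antipodal, and points in different parts are adjacent if their inner product exceeds a small positive number. Concentration of measure makes the independence number small. The ends of an edge inside one part have few common neighbors in the other.

\textbf{The R\"odl graph}~\cite{Ro}. R\"odl blew up this graph and thinned the inside of each part at random so that no short cycles remain. Balogh and Lenz~\cite{BL} extended the idea to hypergraphs whose vertices are tuples of points. After the thinning, an octahedron must consist of a path $x_1x_0x_2$ in one part and a path $y_1y_0y_2$ in the other. Such pairs of paths still occur, with $x_1,x_2$ copies of one point and $y_1,y_2$ copies of another.

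We keep the nearly antipodal edges and the thinning, but we treat the two parts differently. A vertex $y$ of the second part carries a point and a sign vector, and a cross edge has to pass two tests. The test involving the sign vector makes it unlikely that $y$ is adjacent to both ends of a given edge $x_0x_1$. The test involving the point takes place in a much higher dimension, and it leaves the ends of an edge $y_0y_1$ with common neighbors of only a few types. Since the sign vectors at the two ends of $y_0y_1$ need not be related, we can require both to avoid the few paths $x_1x_0x_2$ that would complete an octahedron. The increase in dimension is the reason that the exponent drops from $1/2$ to $1/3$.

\section{Construction}\label{secconstr}

Fix $r,L,\sigma,\tau$ as in Theorem~\ref{constr}. Let $C_0\ge8100r$ be an integer depending only on $r$, large enough for (P5) to apply below. For $1\le j\le r$ define
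\[
k_j=(C_0\sigma)^j\lceil L\rceil,\qquad m_j=\Bigl\lceil\sqrt{rk_j/L}\Bigr\rceil,\qquad Q_j=Q(rk_j,m_j),
\]
\[
U_j=\bigl\{u\in m_j^{-1}\mathbb Z^{rk_j}:|u|\le5\sqrt L\bigr\}.
\]
We split a vector $z\in\mathbb R^{rk_j}$ into blocks $z^{(1)},\dots,z^{(r)}$ of length $k_j$.

The set $m_jU_j$ consists of integer points of norm at most $10\sqrt{rk_j}$, so comparing volumes gives $|U_j|\le e^{4rk_j}$. Choose a prime $p_j$ with $e^{8rk_j}<p_j<e^{9rk_j}$. A random homomorphism $m_j^{-1}\mathbb Z^{rk_j}\to\mathbb Z_{p_j}$ takes the same value on two given elements of $U_j$ with probability $1/p_j$. We can therefore fix a homomorphism $\psi_j$ that is injective on $U_j$. Put
\[
F_j=\Bigl(\prod_{i<j}\{\pm1\}^{k_i}\Bigr)\times[p_j^{10}],\qquad V_j=Q_j\times F_j,\qquad W_j=\mathbb Z_{p_j}\times F_j .
\]
A vertex $v\in V_j$ thus consists of a point $z(v)\in Q_j$, a sign vector $\xi_i(v)\in\{\pm1\}^{k_i}$ for each $i<j$, and an index in $[p_j^{10}]$. Its \textbf{type} $\pi(v)\in W_j$ is obtained by replacing $z(v)$ with $\psi_j(z(v))$. Since $p_j^{10}\le|F_j|\le p_j^{11}$,
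\begin{equation}\label{sizes}
|W_j|\le e^{108rk_j}\qquad\text{and}\qquad|W_j|^{0.9}\le p_j^{-0.1}|F_j|\le e^{-L}|F_j| .
\end{equation}

Take a graph on $W_j$ as in (P5). Keep an edge $ww'$ only if the first coordinates of $w$ and $w'$ add up to $\psi_j(u)$ for some $u\in U_j$. This $u$ is unique, and we denote it by $u(ww')$. Call the resulting graph $\Gamma_j$.

For $i<j$, \eqref{sizes} gives $k_j\ge75\sigma\log|W_i|$. Apply (P4) with $s=25\sigma$ and $R=5\sqrt L$ to get a map $\phi_{ij}:W_i\to\{\pm1\}^{k_j}$. Then for every $u\in U_j$ the set
\[
E_{ij}(u)=\bigl\{w\in W_i:\ip{u^{(i)}}{\phi_{ij}(w)}>2\tau\sqrt{k_j}\bigr\}
\]
has fewer than $25\sigma$ elements. Call $\xi\in\{\pm1\}^{k_i}$ \textbf{bad for $u$} if $\Gamma_i$ contains a path $w_1w_0w_2$ such that
\[
w_1,w_2\in E_{ij}(u),\quad w_1\ne w_2,\qquad\text{and}\qquad\ip{u(w_1w_0)^{(j)}}{\xi}>2\tau\sqrt{k_i}.
\]

We define a graph $G_0$ on the disjoint union of $V_1,\dots,V_r$. Two vertices $v,v'\in V_j$ are adjacent if all of the following hold:
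\begin{itemize}
\item $u=z(v)+z(v')$ lies in $U_j$;
\item $\pi(v)\pi(v')$ is an edge of $\Gamma_j$;
\item for every $i<j$, neither $\xi_i(v)$ nor $\xi_i(v')$ is bad for $u$.
\end{itemize}
In this case $u(\pi(v)\pi(v'))=z(v)+z(v')$. For $i<j$, vertices $x\in V_i$ and $y\in V_j$ are adjacent if
\begin{equation}\label{cross}
\ip{z(x)^{(j)}}{\xi_i(y)}>\tau\sqrt{k_i}\qquad\text{and}\qquad\ip{z(y)^{(i)}}{\phi_{ij}(\pi(x))}>\tau\sqrt{k_j}.
\end{equation}

\begin{lemma}\label{girth}
Distinct neighbors of a vertex in $G_0[V_j]$ have distinct types, and $G_0[V_j]$ contains no $C_3$ and no $C_4$.
\end{lemma}

\begin{proof}
If $v'$ is a neighbor of $v$, then $z(v')=u(\pi(v)\pi(v'))-z(v)$. So $v$ and $\pi(v')$ determine $v'$. It follows that $\pi$ maps a cycle of length $3$ or $4$ to a cycle of the same length in $\Gamma_j$, and there is none.
\end{proof}

\begin{lemma}\label{nopaths}
Let $i<j$. There are no paths $x_1x_0x_2$ in $G_0[V_i]$ and $y_1y_0$ in $G_0[V_j]$ such that $y_1$ is adjacent to $x_0,x_1,x_2$ and $y_0$ is adjacent to $x_1,x_2$.
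\end{lemma}

\begin{proof}
Suppose there are. Let $u=z(y_0)+z(y_1)$ and $w_a=\pi(x_a)$ for $a=0,1,2$. By Lemma~\ref{girth}, $w_1w_0w_2$ is a path in $\Gamma_i$ with $w_1\ne w_2$. For $a=1,2$, adding the second inequality of \eqref{cross} for the edges $x_ay_0$ and $x_ay_1$ shows that $w_a\in E_{ij}(u)$. Adding the first inequality for $x_0y_1$ and $x_1y_1$ gives
\[
\ip{u(w_1w_0)^{(j)}}{\xi_i(y_1)}>2\tau\sqrt{k_i}.
\]
Thus $\xi_i(y_1)$ is bad for $u$, although $y_0y_1$ is an edge.
\end{proof}

\begin{lemma}\label{indep}
For every $j$, $\alpha(G_0[V_j])<3e^{-L}|V_j|$.
\end{lemma}

\begin{proof}
Fix $u\in U_j$ and $i<j$. Since $\Gamma_i$ has no $C_4$, fewer than $(25\sigma)^2$ paths $w_1w_0w_2$ have both ends in $E_{ij}(u)$. By (P3), the proportion of vectors in $\{\pm1\}^{k_i}$ that are bad for $u$ is at most
\[
(25\sigma)^2\exp\Bigl(-\frac{4\tau^2k_i}{50L}\Bigr)\le625e^{2L}\exp\Bigl(-\frac{2C_0L}{25}\Bigr)\le\frac{e^{-L}}r .
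\]
So at most $e^{-L}|F_j|$ elements of $F_j$ contain a sign vector that is bad for $u$.

Now let $A\subseteq V_j$ have density at least $3e^{-L}$, and put $A_z=\{f\in F_j:(z,f)\in A\}$. The points $z$ with $|A_z|\ge2e^{-L}|F_j|$ have density at least $e^{-L}$ in $Q_j$. By (P1), there are two such points $z,z'$ with $u=z+z'\in U_j$. Delete from $A_z$ and $A_{z'}$ the elements containing a sign vector that is bad for $u$, and call the remaining sets $B$ and $B'$. Each has size at least $e^{-L}|F_j|\ge|W_j|^{0.9}$. The graph given by (P5) therefore has an edge between $\{\psi_j(z)\}\times B$ and $\{\psi_j(z')\}\times B'$. The first coordinates of its ends add up to $\psi_j(u)$, so it belongs to $\Gamma_j$. The corresponding vertices of $\{z\}\times B$ and $\{z'\}\times B'$ lie in $A$ and are adjacent.
\end{proof}

\begin{lemma}\label{cliques}
If $v_j\in V_j$ are chosen uniformly and independently, then $v_1,\dots,v_r$ form a clique with probability at least $P^{r(r-1)}$, where $P$ is as in Theorem~\ref{constr}.
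\end{lemma}

\begin{proof}
Let $P_j$ be the probability in (P2) for $Q(k_j,m_j)$. Since $k_j\ge L$ and $\tau^2\le k_j/C_0$, we have $P_j\ge P$ for suitable $c_1,C_1$.

First expose everything except the blocks $z(v_j)^{(i)}$ with $i<j$. This decides the first inequality of \eqref{cross} for every pair $i<j$. These $\binom r2$ events depend on disjoint sets of variables, and the event for $i<j$ has probability $P_i$. Then expose the remaining blocks of $v_2,v_3,\dots,v_r$ in this order. When we reach $v_j$, the types of $v_1,\dots,v_{j-1}$ are known. The second inequalities for the pairs $i<j$ involve different blocks of $z(v_j)$, so they hold independently, each with probability $P_j$.
\end{proof}

\section{Proofs of Theorems \ref{octa}, \ref{general}, and \ref{constr}}\label{secproofs}

\begin{proof}[Proof of Theorem~\ref{constr}]
We have $k_j=O(L\sigma^r)$ and $\log m_j=O(\log\sigma)$, with constants depending only on $r$. Hence $\log|V_j|=O(L\sigma^r\log\sigma)$. For large $C_1$ this gives $|V_j|\le\sqrt n$, and also $r\sqrt n\le e^{-L}n$.

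Let the $j$th part of $G$ consist of $\lfloor n/(r|V_j|)\rfloor$ disjoint copies of $G_0[V_j]$. Join two vertices in different parts if their originals are adjacent in $G_0$. Add at most $r\sqrt n$ isolated vertices to bring the total to $n$. Lemma~\ref{indep} gives (ii), and Lemma~\ref{cliques} gives (iii).

Suppose that $G$ contains a copy of $K_{r+1}(2)$. Any four of its vertices span a $C_3$ or a $C_4$, so by Lemma~\ref{girth} each part contains at most three of them. There are $2r+2$ vertices, so two parts $i<j$ contain exactly three each. A triangle-free triple in $K_{r+1}(2)$ is a path whose ends form one of the classes of size two. We obtain paths $x_1x_0x_2$ in part $i$ and $y_1y_0y_2$ in part $j$, and each of $x_1,x_2,y_1,y_2$ is adjacent to all vertices of the other path. Each path lies within one copy of $G_0[V_i]$ or $G_0[V_j]$, so this contradicts Lemma~\ref{nopaths}.
\end{proof}

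\begin{proof}[Proof of Theorem~\ref{octa}]
We may assume that $\epsilon<1/16$. Apply Theorem~\ref{constr} with $r=2$,
\[
L=c(\log n/\log\log n)^{1/3}+2\qquad\text{and}\qquad\sigma=\lceil L/\epsilon^2\rceil .
\]
Then $L\sigma^2\log\sigma=O(c^3\epsilon^{-4}\log n)$, so its hypothesis holds when $c$ is small. The graph has independence number at most $e^{2-L}n$. As $\tau\le\epsilon$, it has at least $(\frac14-o(1))(\frac12-\epsilon)^2n^2\ge(\frac1{16}-\epsilon)n^2$ edges. This proves (i). Part (ii) is Theorem~\ref{upper} with $r=2$, where $\Lambda=\omega^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
The upper bound is a case of Theorem~\ref{upper}. For the lower bound, put $L^*=(\log n/\log\log n)^{1/(r+1)}$. At $L=L^*$ the claimed bound is of order $n^r$, so by monotonicity we may assume that $L\ge L^*$. Let $a=(\log n)/L$ and
\[
\sigma=\Bigl\lfloor\bigl(a/(2C_1\log a)\bigr)^{1/r}\Bigr\rfloor .
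\]
For small $c$ and large $n$ we have $2\le\sigma\le\min\{a,e^L\}$ and $C_1(L+2)\sigma^r\log\sigma\le\log n$. Apply Theorem~\ref{constr} with $L+2$ in place of $L$. Then $\tau^2=O(L/\sigma)=O(\Lambda\log^{1/r}a)$, and (iii) gives the required number of cliques.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{multi}]
For (i), a graph with $\Omega(n^2)$ edges has $b$ vertices with $\Omega(n)$ common neighbors. If its independence number is $o(n)$, these neighbors span a star $K_{1,a}$. In (ii) we have $K_{2,2,2}\subseteq H\subseteq H_2(T)$ for a star $T$, so Theorems~\ref{octa} and~\ref{upper} apply. In (iii), $H$ contains $K_4$ and splits into two induced stars, so \eqref{sudakov} and \eqref{flz} apply.

An induced forest in $H$ has at most one vertex outside some class. Hence the graphs in (iv) do not split into two induced forests. For them, take a balanced complete bipartite graph and place in each side a graph of girth greater than $|V(H)|$ with independence number at most $n^{1-\delta}$, which exists by~\cite{Er59}.
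\end{proof}

\section{Lower bounds on the threshold function}\label{seclower}

We now prove Theorem~\ref{upper}. As in dependent random choice~\cite{Su,FS}, we take an edge inside the common neighborhood of a random sample. The usual argument looks for one edge with a large common neighborhood. We use instead the whole distribution of the chosen edge. If the sample has size $t$ and this distribution is spread over about $e^\lambda$ edges at each vertex, then requiring one more common neighbor costs a factor of only about $e^{-\lambda/t}$. When the values of $\lambda$ in two parts differ by a factor much smaller than $t$, both parts have enough edges to pay these costs.

We begin with two lemmas of a standard kind. A \textbf{weight} on a finite set is a nonnegative function with sum at most $1$. Fix the tree $T$, with $h$ vertices and classes $T_0,T_1$, and write every edge of $T$ as an ordered pair with its end in $T_1$ first.

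\begin{lemma}\label{tree}
Let $|V|\le n$, and let $\mu$ be a weight on the ordered pairs of distinct elements of $V$ with all values at most $\epsilon/n$. Let $\nu$ be a weight on a set $Z$, and let $S_z\subseteq V^2$ for $z\in Z$. If
\[
\sum_z\nu(z)\mu(S_z)\ge\rho\ge48h\epsilon,
\]
then there is an injection $V(T)\to V$ for which the elements $z$ such that every edge of $T$ is mapped into $S_z$ have $\nu$-weight at least $(\rho/48)^h$.
\end{lemma}

\begin{proof}
Put $g(v)=1/n+\sum_{v'}(\mu(v,v')+\mu(v',v))$, so that $\sum_vg(v)\le3$. We map $T$ into $V$ at random, one leaf at a time. The first edge is sent to $(v,v')$ with probability $\mu(v,v')$. A new neighbor of a vertex with image $v$ is sent to $v'$ with probability $\mu(v,v')/g(v)$ if the old vertex is in $T_1$, and with probability $\mu(v',v)/g(v)$ otherwise. At each step the process fails with the remaining probability.

The elements $z$ with $\mu(S_z)\ge\rho/2$ have $\nu$-weight at least $\rho/2$. Fix one of them. As long as there is a $v$ such that the remaining pairs of $S_z$ starting at $v$ have positive weight less than $\rho g(v)/24$, delete those pairs. In the same process, treat the pairs ending at $v$ likewise. The total weight deleted is at most $\rho/4$. So the first edge is sent to a surviving pair with probability at least $\rho/4$. If all edges so far went to surviving pairs, then the next edge goes to a surviving pair and uses a new vertex with probability at least $\rho/24-h\epsilon\ge\rho/48$.

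Thus with probability at least $(\rho/48)^{h-1}$ we get an injection sending all edges into $S_z$. The process does not depend on $z$, so averaging over $z$ finishes the proof.
\end{proof}

The second lemma is Erd\H{o}s's argument from~\cite{Er64}.

\begin{lemma}\label{box}
Let $|V|=n$, let $q\ge0$, and let $S\subseteq V^q\times Z$ have density at least $\rho$, where $Z$ is finite and $\rho^{h^q}>qh^2/n$. Then there are $h$-element sets $X_1,\dots,X_q\subseteq V$ such that the elements $z$ with $X_1\times\dots\times X_q\times\{z\}\subseteq S$ have density at least $\rho^{h^q}-qh^2/n$ in $Z$.
\end{lemma}

\begin{proof}
Form each $X_i$ from $h$ independent uniform elements of $V$. By $q$ applications of Jensen's inequality, the expected density of such $z$ is at least $\rho^{h^q}$. The probability of a repetition within some $X_i$ is at most $qh^2/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
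Let $C=2r^r$, and let $c$ be sufficiently small in terms of $r$ and $h$. Put $D=c\Lambda$ and $d=e^{-D}$. Suppose that $G$ is an $H_r(T)$-free graph with $n$ vertices, $\alpha(G)\le e^{-L}n$, and more than $Cdn^r$ copies of $K_r$. Then $D\ge1$, and
\[
L/D=c^{-1}(\log n/L)^{1/r}\ge1/c .
\]
So $L$, $L/D$ and $n\ge e^L$ are all as large as we wish in terms of $r$ and $h$. Set
\[
N=n^{r-1},\qquad\kappa=h^{r-1},\qquad\beta=e^{-L/(2\kappa)},\qquad t=\Bigl\lfloor\frac L{4D}\Bigr\rfloor,\qquad\lambda_0=\frac{tL}{4\kappa}.
\]
Note that $\lambda_0/t\ge D\ge1$ and $(\beta/d)^t\le e^{-\lambda_0}$.

A random partition of $V(G)$ into $r$ parts gives at least $2dn^r$ cliques with one vertex in each part. Repeatedly delete vertices lying in fewer than $dN$ of the remaining such cliques. We are left with disjoint sets $V_1,\dots,V_r$ and a family $\KK\subseteq V_1\times\dots\times V_r$ of at least $dn^r$ cliques. For $x\in V_i$, let $\KK(x)$ be the set of $(r-1)$-tuples that form a member of $\KK$ with $x$. Then $dN\le|\KK(x)|\le N$. Call an edge $xx'$ of $G[V_i]$ \textbf{light} if $|\KK(x)\cap\KK(x')|<\beta N$, and \textbf{heavy} otherwise.

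\medskip\noindent\textbf{Step 1: every subset of $V_i$ with more than $e^{-L/2}n$ vertices contains a light edge.}
Let $M=\lceil48h/\beta\rceil\le e^{L/2}$. Suppose that some graph of heavy edges in $V_i$, on $n'$ vertices, has minimum degree at least $M$. The uniform weight on its ordered edges has values at most $1/(Mn')$. Apply Lemma~\ref{tree} to this weight with $\rho=\beta$. Here $z$ runs over $\prod_{j\ne i}V_j$ with $\nu(z)=1/N$, and $S_z$ consists of the ordered edges $(x,x')$ with $z\in\KK(x)\cap\KK(x')$. We get a copy of $T$ such that at least $(\beta/48)^hN$ tuples lie in $\KK(x)$ for all of its vertices $x$.

Apply Lemma~\ref{box} to these tuples with $q=r-2$. It gives $h$-sets in $r-2$ of the other parts, and a set $X$ in the last part with
\[
|X|\ge\bigl(48^{-\kappa}e^{-L/2}-rh^2/n\bigr)n\ge h\,\alpha(G).
\]
These $r-1$ sets and the copy of $T$ are pairwise completely joined. The graph $G[X]$ has chromatic number at least $h$, so it has a subgraph of minimum degree at least $h-1$ and contains $T$. This gives a copy of $H_r(T)$, a contradiction.

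Hence the graph of heavy edges in $V_i$ is $M$-colorable. A set with no light edge therefore has at most $M\alpha(G)\le e^{-L/2}n$ vertices.

\medskip\noindent\textbf{Step 2: a weight on the light edges.}
Fix $i$. For every sequence $\mathbf y=(y_1,\dots,y_t)$ of tuples in $\prod_{j\ne i}V_j$, fix a maximal matching of light edges inside
\[
\{x\in V_i:y_1,\dots,y_t\in\KK(x)\}.
\]
By Step 1 it leaves at most $e^{-L/2}n$ vertices of this set uncovered.

Choose $x\in V_i$ with probability $|\KK(x)|/|\KK|$, which is at most $1/(dn)$. Then choose $y_1,\dots,y_t\in\KK(x)$ uniformly and independently. Each $(x,y_\ell)$ is a uniform member of $\KK$, and each outcome $(x,\mathbf y)$ has probability at most $1/(n(dN)^t)$. So $x$ is uncovered by the matching of $\mathbf y$ with probability at most $e^{-L/2}d^{-t}\le e^{-L/4}$.

Let $\mu_i(x,x')$ be the probability that $x$ is chosen and is matched to $x'$. For this to happen, $xx'$ must be light and all $y_\ell$ must lie in $\KK(x)\cap\KK(x')$. Therefore
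\[
\mu_i(x,x')\le\frac{(\beta N)^t}{n(dN)^t}\le\frac{e^{-\lambda_0}}n .
\]
A \textbf{scale} is a number $\lambda=2^a\lambda_0<2\log n$, where $a\ge0$ is an integer. A pair \textbf{has scale $\lambda$} if
\[
e^{-2\lambda}/n<\mu_i(x,x')\le e^{-\lambda}/n .
\]
Let $\mu_i^\lambda$ be the restriction of $\mu_i$ to these pairs. There are at most $ne^{2\lambda}$ of them. A pair that has no scale has weight at most $n^{-3}$, so such pairs have total weight at most $1/n$.

\medskip\noindent\textbf{Step 3: most cliques are good at some scale.}
Put $A=42r$. Call a clique $(x,y)\in\KK$, where $x\in V_i$, \textbf{$(i,\lambda)$-good} if
\[
\sum_{x':\,y\in\KK(x')}\mu_i^\lambda(x,x')\ge\frac{e^{-A\lambda/t}}n .
\]
Call it \textbf{$i$-bad} if it is not $(i,\lambda)$-good for any scale $\lambda$. We claim that at most $|\KK|/(2r)$ cliques are $i$-bad.

Let $b(x,x')$ be the number of $y\in\KK(x)\cap\KK(x')$ such that $(x,y)$ is $i$-bad. For every scale $\lambda$,
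\[
\sum_{x,x'}\mu_i^\lambda(x,x')\,b(x,x')\le|\KK|\,\frac{e^{-A\lambda/t}}n\le Ne^{-A\lambda/t}.
\]
So the pairs of scale $\lambda$ with $b(x,x')>Ne^{-A\lambda/(2t)}$ have total weight at most $e^{-A\lambda/(2t)}$.

Consider any other pair $(x,x')$ of scale $\lambda$. In the experiment of Step 2, the probability that $x$ is chosen and at least $t/(4r)$ of the $y_\ell$ are among the tuples counted by $b(x,x')$ is at most
\[
\frac1{dn}\,2^t\bigl(e^{-A\lambda/(2t)}/d\bigr)^{t/(4r)}\le\frac1n\exp\Bigl(2\lambda-\frac{(A/2-1)\lambda}{4r}\Bigr)\le\frac{e^{-3\lambda}}n .
\]
Here we used $\lambda/t\ge D\ge1$. Summed over the pairs of scale $\lambda$, this is at most $e^{-\lambda}$.

If $x$ is matched to $x'$, then every $y_\ell$ for which $(x,y_\ell)$ is $i$-bad is counted by $b(x,x')$. So the probability that at least $t/(4r)$ of the cliques $(x,y_\ell)$ are $i$-bad is at most
\[
e^{-L/4}+\frac1n+\sum_\lambda\bigl(e^{-A\lambda/(2t)}+e^{-\lambda}\bigr)\le\frac1{4r},
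\]
because the scales form a geometric progression and $\lambda_0/t=L/(4\kappa)$ is large. The expected proportion of $i$-bad cliques among the $(x,y_\ell)$ is then at most $1/(2r)$. Each of them is uniform in $\KK$, and the claim follows.

\medskip\noindent\textbf{Step 4: two parts have close scales.}
By the definition of $D$ and since $L/D\le8t$,
\[
2\log n=2c^rL(L/D)^r\le2(8c)^rLt^r=\lambda_0(\eta t)^{r-1},\qquad\text{where }\eta^{r-1}=8\kappa(8c)^r .
\]
We can make $\eta$ as small as we wish by the choice of $c$. In particular the number $J$ of scales is at most $1+r\log_2L$, and so $2J^r\le e^{\lambda_0/t}$.

By Step 3, at least half of the cliques in $\KK$ are not $i$-bad for any $i$. Hence there are scales $\lambda_1,\dots,\lambda_r$ such that at least $dn^r/(2J^r)$ cliques are $(i,\lambda_i)$-good for every $i$. These $r$ scales lie between $\lambda_0$ and $\lambda_0(\eta t)^{r-1}$. After renumbering the parts, we may therefore assume that
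\[
\lambda_1\le\lambda_2\le\eta t\lambda_1 .
\]
Write $\mu=\mu_1^{\lambda_1}$ and $\mu'=\mu_2^{\lambda_2}$. Both weights are supported on edges of $G$ and have values at most $e^{-\lambda_1}/n$.

\medskip\noindent\textbf{Step 5: the embedding.}
Let $x,x'\in V_1$, $y,y'\in V_2$ and $z\in V_3\times\dots\times V_r$, where $z$ is the empty tuple if $r=2$. Call $(x,x',y,y',z)$ \textbf{compatible} if $(x,y,z)$, $(x',y,z)$ and $(x,y',z)$ all belong to $\KK$. Summing over the cliques $(x,y,z)$ found in Step 4 gives
\[
\sum_{\text{compatible}}\frac{\mu(x,x')\,\mu'(y,y')}{n^{r-2}}\ge\frac d{2J^r}\,e^{-A(\lambda_1+\lambda_2)/t}\ge e^{-(2A+2)\lambda_2/t}\ge\rho,
\]
where $\rho=e^{-(2A+2)\eta\lambda_1}$. Since $\eta\lambda_1\ge\lambda_0/t$ is large, $\rho\le1/48$. Since $\eta$ is small,
\begin{equation}\label{room}
\rho^{3h^r}\ge e^{-\lambda_1/4}\ge\max\bigl\{48he^{-\lambda_1},\,n^{-1/2}\bigr\}.
\end{equation}

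Apply Lemma~\ref{tree} to $\mu'$, with the triples $(x,x',z)$ as the index set and $\nu(x,x',z)=\mu(x,x')/n^{r-2}$. To each triple we assign the pairs $(y,y')$ in the support of $\mu'$ that are compatible with it. We obtain a copy $T'$ of $T$ in $G[V_2]$ such that the triples compatible with every edge of $T'$ have weight at least $(\rho/48)^h\ge\rho^{2h}$.

Apply Lemma~\ref{tree} again, now to $\mu$, with the tuples $z$ as the index set and $\nu(z)=1/n^{r-2}$. To each $z$ we assign the pairs $(x,x')$ in the support of $\mu$ such that $(x,x',z)$ is compatible with every edge of $T'$. Both applications are allowed by \eqref{room}. We obtain a copy of $T$ in $G[V_1]$ and at least $\rho^{3h^2}n^{r-2}$ tuples $z$ that are compatible with every pair consisting of an edge of this copy and an edge of $T'$.

By the definition of compatibility, $G$ contains all edges between the two trees except possibly those between $T_0$ and $T_0'$. Moreover, each of these tuples $z$ is a clique joined to all vertices of both trees. By \eqref{room} and Lemma~\ref{box}, applied with $q=r-2$ and $|Z|=1$, these tuples include a product $X_3\times\dots\times X_r$ of $h$-element sets. The two trees and the sets $X_3,\dots,X_r$ form a copy of $H_r(T)$. This contradiction proves the theorem.
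\end{proof}

\section{Open problems}\label{secopen}

\begin{itemize}
\item The two parts of Theorem~\ref{octa} differ by a factor $(\log\log n)^{1/3}$ in the exponent, and we do not know which is closer to the truth. In our construction the loss comes from the number $m_j$ of grid points in each coordinate. The gap between \eqref{sudakov} and \eqref{flz} has a similar source, so it would be natural to attack the two together.

\item Suppose that $H$ splits into two induced forests and $\theta(H)>0$. Must $H$ have a threshold exponent, and must it be $1/3$ or $1/2$? Corollary~\ref{multi} confirms this for complete multipartite graphs.

\item Is there a graph $H$ with $\theta(H)>0$ for which $\rt(n,H,n/(\log n)^C)=o(n^2)$ for some constant $C$?
\end{itemize}

\end{document}
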